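\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Lines on the Characteristic Surface and Sharp Pointwise Convergence for Dispersive Equations of Higher Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study pointwise convergence to the initial datum for $i\hbar\partial_tu+P(D)u=0$ in $\R^n$, where $P$ is a real polynomial of degree $k$ with non-singular leading form. For every such symbol of odd degree, the critical Sobolev exponent equals $1/2$ if $n\ge k$, and it is at least $n/(2(n+1))$ if $n<k$. In the plane we prove convergence for $s>1/3$ when the leading form is diagonal or cubic. This determines the critical exponent for all third-order equations in the class. We also find the critical exponent for $\mathcal H^\alpha$-a.e.\ convergence when the degree is odd and $n$ and $\alpha$ are large, and we improve the known counterexamples in even degree.
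\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a real polynomial of degree $k\ge2$ on $\R^n$, $n\ge2$. The solution of $i\hbar\partial_tu+P(D)u=0$ with datum $f$, where $\hbar=1/(2\pi)$ and $D=-i\hbar\partial$, is
\[
T_tf(x)=\int\widehat f(\xi)\,e(x\cdot\xi+tP(\xi))\,d\xi ,
\]
understood as the limit of its smooth truncations. For $0<\alpha\le n$ we ask for the value of
\[
s_c(\alpha)=\inf\Big\{s\ \Big|\ \lim_{t\to0}T_tf=f\quad\mathcal H^\alpha\text{-a.e.\ for every }f\in H^s(\R^n)\Big\},
\]
which is invariant under linear changes of variables. We assume throughout that the leading form $P_k$ is \emph{non-singular}, that is, $\nabla P_k\neq0$ on $\C^n\setminus\{0\}$. The lower-order terms are arbitrary, and the coefficients need not be rational. We prove the following.

\medskip
\textbf{Positive results}
\begin{itemize}
\item Theorem~\ref{thm:plane}: $s_c(2)\le1/3$ for diagonal and for cubic symbols in the plane.
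\end{itemize}

\textbf{Negative results}
\begin{itemize}
\item Theorem~\ref{thm:odd}: for every symbol of odd degree, $s_c(n)=1/2$ if $n\ge k$, and $s_c(n)\ge\frac n{2(n+1)}$ otherwise.
\item Theorem~\ref{thm:diag}: fractal bounds for diagonal symbols, which are sharp for large $\alpha$ if $n\ge k$.
\item Theorems~\ref{thm:even} and \ref{thm:all}: counterexamples that also apply to convex symbols.
\end{itemize}

\subsection{Motivation}
For $P=|\xi|^2$ this is Carleson's problem, and $s_c(n)=\frac n{2(n+1)}$ by the work of Bourgain \cite{Bo}, Du, Guth and Li \cite{DGL}, and Du and Zhang \cite{DZ}. For indefinite quadratic forms, Rogers, Vargas and Vega \cite{RVV} showed that $s_c(n)=1/2$. In general, Eceizabarrena and Ponce-Vanegas \cite[Theorem 1.1]{EPV} proved the non-dispersive bound
\begin{equation}\label{eq:nondisp}
s_c(\alpha)\le(n-\alpha+1)/2.
\end{equation}
They state it for homogeneous symbols; Section~\ref{sec:reduction} shows that lower-order terms are harmless.

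The main theorem of \cite{EPV}, Theorem 1.4 there, extends the counterexample of An, Chu and Pierce \cite{ACP} to $\alpha<n$ and to rational symbols $\xi_1^k+W(\xi_2,\dots,\xi_n)$. With $d=n-\alpha$, it gives three lower bounds for $s_c(\alpha)$ on consecutive intervals:
\begin{equation}\label{eq:EPV}
(i)\ \ \frac14+\frac d2+\frac{n-1-2kd}{4(n(k-1)+1)},\qquad
(ii)\ \ \frac14+\frac{(n-1)(1+2d)}{4(n+k-1)},\qquad
(iii)\ \ \frac14+\frac{(n-1)(1+d)}{4k}.
\end{equation}
The first holds for $d\le\frac{n-1}{2k}$. The third appears only if $k>2(n-1)$ and $d\ge\frac{n-1}{k-n+1}$. In every case $d\le\frac12+\frac{n-1}k$, and the bound is at most the expression $(ii)$. Chu and Pierce \cite{CP} treated further special forms with $\alpha=n$, and asked what happens for a generic one.

Recently Chu \cite{Chu} generalized the example of \cite{RVV}. In geometric terms, she showed that $s_c(n)\ge\frac{j-1}{2j}$ if the graph of $P_k$ has contact of order $j$ with a non-horizontal line, and $s_c(n)\geq1/2$ if it contains such a line. This settles the problem for a special class of forms. For diagonal forms that are indefinite or of odd degree, and for generic binary forms of odd degree, she deduced $s_c(n)\ge1/3$.

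\subsection{Positive results}

\begin{thm}\label{thm:plane}
Let $n=2$. Suppose that $P_k=\xi_1^k\pm\xi_2^k$ with $k\ge3$, or that $k=3$. Then for every $s>1/3$,
\[
\big\|\sup_{t}|T_tf|\big\|_{L^2(B(0,1))}\lesssim\|f\|_{H^s(\R^2)}.
\]
In particular, $s_c(2)\le1/3$.
\end{thm}

The convex symbols $\xi_1^k+\xi_2^k$, $k$ even, were studied by Li, Zhao and Zhao \cite{LZZ}. All the other symbols in the theorem have regions of negative curvature, and for them the exponent $1/3$ is sharp. They include the Zakharov--Kuznetsov symbol $\xi_1(\xi_1^2+\xi_2^2)$, for which convergence was known for $s>1/2$; see \cite{RVV,LR}.

The method of \cite{DZ} does not reach $1/3$ here, because wave packets can concentrate on thin plates, as they do for the saddle. We show that heavily weighted plates pass through each point in only a few directions. These directions are handled by rescaling, using that the surface is not ruled.

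\subsection{Negative results}
Our main result shows that in odd degree the non-dispersive bound is attained as soon as $n\ge k$.

\begin{thm}\label{thm:odd}
Let $k\ge3$ be odd and let $P_k$ be any non-singular form.
\begin{enumerate}
\item[(a)] If $n\ge k$, then $s_c(n)=1/2$.
\item[(b)] If $n<k$, then $s_c(n)\ge\frac n{2(n+1)}$.
\item[(c)] If $m\ge1$ and $n\ge2\binom{m+k}k-3$, then $s_c(\alpha)=(n-\alpha+1)/2$ for $n-m+1\le\alpha\le n$.
\end{enumerate}
\end{thm}

\begin{cor}
If $k=3$, then $s_c(n)=1/3$ for $n=2$ and $s_c(n)=1/2$ for $n\ge3$.
\end{cor}

To find the required real lines we combine Borsuk's theorem with a dimension bound for the complex lines of high contact with a smooth hypersurface (Theorem~\ref{thm:contact}). For diagonal forms the lines are explicit, and we can treat all $\alpha>n/2$.

\begin{thm}\label{thm:diag}
Let $P_k=\sum_i(-1)^i\xi_i^k$, which for odd $k$ is equivalent to $\sum_i\xi_i^k$. Then
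\[
s_c(\alpha)\ge\frac{n-\alpha}2+\frac{2\alpha-n}{2(2\lceil\alpha\rceil-n+1)},\qquad n/2<\alpha\le n.
\]
If $2\lfloor\alpha\rfloor\ge n+k$, then $s_c(\alpha)=(n-\alpha+1)/2$.
\end{thm}

The first bound is at least the expression $(ii)$ of \eqref{eq:EPV} with $k$ replaced by $2$. Hence, for these symbols and $k\ge3$, it strictly improves \eqref{eq:EPV} at every $\alpha$.

When $P_k$ is strictly convex its graph contains no lines, and we use arithmetic instead.

\begin{thm}\label{thm:even}
Let $P_k=\sum_i\xi_i^k$ and $0\le d=n-\alpha\le\frac{n-1}{2k}$. Then
\[
s_c(\alpha)\ge\frac14+\frac d2+\frac{n-1-2kd}{4(n+2k-3)}.
\]
\end{thm}

The denominator $n+2k-3$ is smaller by $(n-2)(k-2)$ than its counterpart $n(k-1)+1$ in $(i)$. In particular $s_c(n)\to1/2$ as $n\to\infty$, whereas the exponent of \cite{ACP,EPV} tends to $\frac14+\frac1{4(k-1)}$. Our last bound does not depend on the symbol at all.

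\begin{thm}\label{thm:all}
If $n\ge4$, then $s_c(n)\ge\frac14+\frac{n-3}{12(n-1)}$. This also holds for $P=|\xi|^k$ with any real $k>1$.
\end{thm}

We know of no earlier bound above $1/4$ for generic forms of even degree, or for $|\xi|^k$ with $k\neq2$ (compare \cite{CP,EY}).

These results leave some cases open. We do not know whether Theorem~\ref{thm:odd}(b) is sharp for $\sum_i\xi_i^k$ when $3\le n<k$. We do not determine $s_c(n)$ for convex symbols of degree $k\ge4$. For general $W$, parts of $(i)$ and $(ii)$ remain the best known bounds, although $(iii)$ is always improved (Remark~\ref{rmk:iii}). We make no claim at the endpoint $s=s_c(\alpha)$.

\subsection*{Outline of the paper}
\begin{itemize}
\item Positive results: in Section~\ref{sec:positive} we prove Theorem~\ref{thm:plane}.
\item Negative results: in Section~\ref{sec:build} we turn flat pieces of the graph into divergent data and prove Theorem~\ref{thm:diag}. Section~\ref{sec:lines} contains the proof of Theorem~\ref{thm:odd}, and Section~\ref{sec:convex} those of Theorems~\ref{thm:even} and \ref{thm:all}.
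\end{itemize}

\subsection*{Notations}
We write $e(z)=e^{2\pi iz}$ and $x=(x_1,x')$. The symbols $\lesssim$, $\simeq$ and $O(\cdot)$ hide constants that may depend on $P$ and on the small exponent $\epsilon$, but not on the scale $R$. For a cube $Q$, $w_Q$ is a weight adapted to $Q$ that decays like a large power. For a measure $\nu$ we put $\nu[E]=\sup_z\nu(E+z)$.

\section{Convergence results}\label{sec:positive}

\subsection{Reduction to a weighted estimate}\label{sec:reduction}
Let $\widehat f$ be supported in $\{|\xi|\simeq R\}$, $R\gg1$. The function $G(x,t)=T_{t/R^k}f(x/R)$ is the solution with datum $g=f(\cdot/R)$ and symbol $R^{-k}P(R\xi)=P_k(\xi)+O(1/R)$. Split the unit annulus into $O(1)$ cubes, on each of which some derivative $\partial_i$ of this symbol has size $\simeq1$. Using the symbol as a variable in place of $\xi_i$, Plancherel's theorem bounds the $L^2$ norm of the corresponding part of $G$ on each hyperplane $x_i=\text{const}$ by $C\|g\|_2$.

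Let $\phi$ be a Schwartz function with compact Fourier support and $|\phi|\ge1$ on $B(0,1)$. Then $F=\phi(x/R)G$ satisfies $\|F\|_{L^2(\R^{n+1})}^2\lesssim R\|g\|_2^2$ and
\begin{equation}\label{eq:supp}
\operatorname{supp}\widehat F\subset\{(\xi,\xi_{n+1}):\ |\xi|\simeq1,\ |\xi_{n+1}-P_k(\xi)|\lesssim1/R\}.
\end{equation}
By Bernstein's inequality, $\int\sup_t|F|^2d\nu\lesssim\nu[B(0,1)]\,\|F\|_2^2$ for every measure $\nu$ on $\R^n$. With Frostman's lemma, this gives \eqref{eq:nondisp} as in \cite{EPV}.

Theorem~\ref{thm:plane} follows from the next proposition. Apply it to the image of Lebesgue measure under $x\mapsto(x,t(x))$, and sum over dyadic $R$.

\begin{prop}\label{prop:weighted}
Let $P_k$ be as in Theorem~\ref{thm:plane}. Let $\mu$ be a measure on $\R^3$ whose projection to the $x$-plane is at most Lebesgue measure. If $F\in L^2(\R^3)$ satisfies \eqref{eq:supp}, then
\[
\int|F|^2d\mu\lesssim R^{-1/3+\epsilon}\|F\|_2^2.
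\]
\end{prop}

We use two known estimates.

\emph{Decoupling} \cite{BD}. Let the functions $G_j$ have Fourier supports within $O(K^{-2})$ of a cylinder over a $C^3$ plane curve of curvature $\simeq1$. Suppose that these supports lie over arcs of length $O(K^{-1})$ with bounded overlap. Then on every cube $Q$ of side $K^2$,
\begin{equation}\label{eq:dec}
\Big\|\sum G_j\Big\|_{L^6(Q)}^2\lesssim K^\epsilon\sum\|G_j\|_{L^6(w_Q)}^2.
\end{equation}

\emph{Trilinear restriction} \cite{BCT}. Let $G_1,G_2,G_3$ have Fourier supports within $O(1/\rho)$ of three bounded $C^2$ patches whose unit normals are uniformly linearly independent. Then on every cube $B$ of side $\rho$,
\begin{equation}\label{eq:tri}
\int_B|G_1G_2G_3|\lesssim\rho^{-3/2+\epsilon}\prod\|G_i\|_{L^2(w_B)}.
\end{equation}
In both estimates the constants depend only on $\epsilon$ and on the stated bounds.

Proposition~\ref{prop:weighted} is invariant under linear changes of $\xi$ and under $P_k\mapsto-P_k$. A non-singular real binary cubic is equivalent to $\xi_1^3+\xi_2^3$ or to $\operatorname{Im}(\xi_1+i\xi_2)^3$. After cutting $\widehat F$ into sectors, three cases remain:
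\begin{itemize}
\item $\xi_1^k-\xi_2^k$ on $0\le\xi_2\le\xi_1$;
\item $\xi_1^k+\xi_2^k$ on the same sector;
\item $\operatorname{Im}(\xi_1+i\xi_2)^3$ on $0\le\arg(\xi_1+i\xi_2)\le\pi/6$.
\end{itemize}
We treat the first case in detail, and the other two in Section~\ref{sec:other}.

\subsection{Caps}
Put $p=2/k<1$, $U=\xi_1^{k/2}=u+w$ and $V=\xi_2^{k/2}=u-w$, so that $P_k=4uw$.

Where $w\le1/R$ we have $|\xi_3|\lesssim1/R$, and Bernstein's inequality in $t$ gives the bound $R^{-1}$. The part $V\le R^{-1/2}$ can be moved to $V\simeq R^{-1/2}$ by a modulation in $x_2$, which only changes the constant in \eqref{eq:supp}. So, losing a power of $\log R$, we may assume that the frequencies lie over
\[
\cR=\{U\simeq1,\ V\simeq\sigma,\ w\simeq\beta\},\qquad\max(\sigma,\beta)=1,\quad\sigma^2\beta\gtrsim1/R,
\]
with $\sigma,\beta$ dyadic. After dilating $\xi_2$, the surface becomes $\Gamma(u,w)=(U^p,\sigma^{1-p}V^p,U^2-V^2)$. The vectors $X=\Gamma_u$ and $Y=\Gamma_w$ satisfy $|\det(X,Y,e_3)|\simeq1$, and direct computation gives
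\begin{equation}\label{eq:structure}
\Gamma_{uu}=\Gamma_{ww}=\omega(uX-wY),\qquad\Gamma_{uw}=\omega(uY-wX)+c_1e_3,
\end{equation}
where $\omega=(p-1)/(UV)$ and $c_1=4(2-p)$. Note that $|\omega|\simeq1/\sigma$, because $k\ne2$.

Fix a small dyadic constant $c_0$. A \emph{cap} is a dyadic rectangle $\theta$ of size $a\times b$ in the variables $(u,w)$ that meets $\cR$, has area $h=ab\gtrsim1/R$, and is of one of two kinds:
\begin{itemize}
\item \emph{small}: $a,b\le c_0\sigma$, $b\le c_0\beta$, and both $\kappa_1=a^2\beta/(\sigma b)$ and $\kappa_2=b^2/(\sigma a)$ are at most $c_0$;
\item \emph{large}: $\sigma<1$ and $c_0\sigma<a=b\le1$.
\end{itemize}
The region $\cR$ is covered by $O(1)$ caps, of size $1\times1$ if $\sigma<1$ and $c_0\times c_0\beta$ if $\sigma=1$.

Let $F_\theta$ be the part of $F$ with frequencies over $\theta$. Fix a base point in $\theta\cap\cR$, and let $L_\theta$ be the matrix with columns $aX,bY,he_3$ at that point. Put $\theta^*=L_\theta^{-T}[-1,1]^3$, so that $|\theta^*|\simeq h^{-2}$. The \emph{coordinates of $\theta$} are obtained by centering the frequencies and applying $L_\theta^{-1}$ to them, and applying $L_\theta^T$ to physical space.

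Put $\eta=a\beta+b$. The projection of $\theta^*$ to the $x$-plane has area $\simeq|L_\theta^Te_3|/|\det L_\theta|\lesssim\eta h^{-2}$. Together with the definition of a cap, this gives
\begin{equation}\label{eq:mass}
\mu[\lambda\theta^*]\lesssim\lambda^2\eta h^{-2}\quad(\lambda>0),\qquad\eta^3\lesssim h.
\end{equation}

Let $\delta$ be small and dyadic, with $Rh\ge\delta^{-2}$. The \emph{$\delta$-squares} of $\theta$ are its dyadic subrectangles of size $\delta a\times\delta b$. If $\theta$ is small, its \emph{$\delta$-strips} are those of size
\[
a\min(1,c_0\delta/\kappa_1)\times\delta b\qquad\text{or}\qquad\delta a\times b\min(1,c_0\delta/\kappa_2).
\]
Let $\cF_\delta$ consist of the $\delta$-squares and $\delta$-strips that meet $\cR$. They are caps, they are small if $\theta$ is, and their areas are at most $\delta h$. Moreover $\sum_{\theta'\in\cF_\delta}\|F_{\theta'}\|_2^2\le3\|F_\theta\|_2^2$. Two strips from different families are disjoint or meet in a $\delta$-square. Thus, if $\mathcal S$ is a union of $O(1)$ members of $\cF_\delta$, then $F_{\mathcal S}$ is a signed sum of $O(1)$ functions $F_{\theta'}$ with $\theta'\in\cF_\delta$.

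\begin{lem}\label{lem:geom}
Let $\theta$ be a cap. Let $M=L_\theta^{-1}(aX,bY,he_3)$, viewed as a function on $\theta\cap\cR$, and call its columns $X',Y',e_3$.
\begin{enumerate}
\item[(i)] $M$ and $M^{-1}$ are bounded, and in the coordinates of $\theta$ the surface is bounded. If $\theta$ is small, it is the graph of a function $\Phi$ with bounded derivatives and $|\det D^2\Phi|\simeq1$. If $\theta$ is large, it lies within $O(\sigma^2/a^2)$ of a cylinder over a curve of curvature $\simeq1$.
\item[(ii)] Let $v$ be a unit vector, and suppose that $\theta$ is small or that $\sigma\le\delta a$. The points where $X'$ or $Y'$ makes an angle $O(\delta)$ with $\pm v$ are covered by $O(1)$ members of $\cF_\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ be small. Let $\partial_1=a\partial_u$ and $\partial_2=b\partial_w$. On the double of $\theta$, \eqref{eq:structure} reads
\begin{gather*}
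\partial_1X'=O(c_0)X'+k_1Y',\qquad\partial_2Y'=k_2X'+O(c_0)Y',\\
\partial_2X'=\partial_1Y'=O(c_0)X'+O(c_0)Y'+c_1e_3.
\end{gather*}
Here $k_i$ has constant sign, $|k_i|\simeq\kappa_i$, and all coefficients have bounded derivatives. Since $M=I$ at the base point, the upper left $2\times2$ block of $M$ is $I+O(c_0)$, and (i) follows.

Write $v=A_1X'+A_2Y'+A_3e_3$. Differentiating this identity, we find that $A_1$ and $A_2$ have derivatives $O(c_0)$, and that
\[
\partial_1A_2=-k_1A_1+O(c_0)A_2,\qquad\partial_1A_3=-c_1A_2,\qquad\partial_2A_3=-c_1A_1.
\]
Suppose $|A_2|+|A_3|\lesssim\delta$ at two points whose coordinates differ by $a\Delta_1$ and $b\Delta_2$ in absolute value. Then $|A_1|\simeq1$ throughout $\theta$. Move from the first point to the second, first in $u$ and then in $w$. At the corner we have $\kappa_1\Delta_1\lesssim|A_2|+\delta$ and $|A_3|\lesssim\delta+\kappa_1\Delta_1$. The second leg then gives $\Delta_2\lesssim\delta+\kappa_1\Delta_1$ and $\kappa_1\Delta_1\lesssim\delta+c_0\Delta_2$. As $c_0$ is small, $\kappa_1\Delta_1+\Delta_2\lesssim\delta$. This proves (ii) for $X'$, and the argument for $Y'$ is symmetric.

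Let $\theta$ be large. The vectors $\Gamma_U$ and $\Gamma_V$ are multiples, of size $\simeq1$, of $(1,0,kU^{2-p})$ and $(0,1,O(\sigma))$. Use the basis $a\Gamma_U,a\Gamma_V,a^2e_3$ at the base point, which differs from $L_\theta$ by a fixed matrix. In it, $aX$ and $aY$ have coordinates
\[
\big(\lambda_1,\ \pm\lambda_2,\ \lambda_1m(U)/a+O(\sigma/a)\big),
\]
where $\lambda_i\simeq1$, $m'\simeq1$, and $m$ vanishes at the base point. This bounds $M$ and $M^{-1}$. It also shows that the direction of $X'$ or $Y'$, known up to $O(\delta)$, determines $U$ up to $O(\delta a+\sigma)$. That proves (ii), because $V\simeq\sigma$. The statement about the cylinder follows from $\xi_3=\xi_1^k+O(\sigma^2)$.
\end{proof}

If $\theta'\subset\theta$ are caps and $M$ is evaluated at the base point of $\theta'$, then
\begin{equation}\label{eq:nest}
L_{\theta'}=L_\theta\,M\operatorname{diag}(a'/a,\,b'/b,\,h'/h).
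\end{equation}
In particular $\theta^*\subset C\theta'^*$.

\subsection{A broad--narrow estimate}
The next proposition adapts the induction of Du and Zhang \cite{DZ}, which rests on the broad--narrow method of \cite{BG}. Decompositions into strips are a familiar tool for surfaces of negative curvature; see for instance \cite{GO}.

\begin{prop}\label{prop:DZ}
Let $\theta_0$ be a cap and $\nu\le\mu$. Suppose that $h\,\nu[\theta^*]\,\nu[Rh\theta^*]\le\Lambda$ for every cap $\theta\subset\theta_0$. Then
\[
\int|F_{\theta_0}|^2d\nu\lesssim R^{-1+\epsilon}(\eta_0\Lambda)^{1/3}\|F_{\theta_0}\|_2^2.
\]
\end{prop}

\begin{proof}
We will choose dyadic constants $1\ll\delta^{-1}\ll K$ depending on $\epsilon$. For a cap $\theta\subset\theta_0$, tile $\R^3$ by translates $Q$ of $K^2\theta^*$. Let $N_\theta$ be the best constant such that
\[
\sum_Q\nu(Q+y)^{2/3}\|F_\theta\|_{L^6(Q)}^2\le N_\theta\|F_\theta\|_2^2\qquad\text{for all $F$ and all }y\in\R^3.
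\]
Since $y$ is arbitrary, we may replace $L^6(Q)$ by $L^6(w_Q)$ at the cost of a constant. If $\theta'\subset\theta$, each tile of $\theta$ lies in a bounded dilate of a tile of $\theta'$, by \eqref{eq:nest}. H\"older's inequality inside these dilates gives
\begin{equation}\label{eq:transfer}
\sum_Q\nu(Q+y)^{2/3}\|F_{\theta'}\|_{L^6(w_Q)}^2\lesssim N_{\theta'}\|F_{\theta'}\|_2^2,
\end{equation}
where the sum is over the tiles of $\theta$ and the constant does not depend on $K$.

By Bernstein's inequality and \eqref{eq:mass},
\[
\int|F_{\theta_0}|^2d\nu\lesssim_K\big(h_0^2\,\nu[\theta_0^*]\big)^{1/3}N_{\theta_0}\|F_{\theta_0}\|_2^2\lesssim\eta_0^{1/3}N_{\theta_0}\|F_{\theta_0}\|_2^2.
\]
It therefore suffices to prove, by induction on $h$, that
\begin{equation}\label{eq:claim}
N_\theta\le C_*(Rh)^\epsilon R^{-1}\Lambda^{1/3}.
\end{equation}
If $Rh\le K^2$, Bernstein's inequality gives $N_\theta\lesssim_K\nu[\theta^*]^{2/3}h^{4/3}\lesssim_KR^{-1}\Lambda^{1/3}$.

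Now let $\theta$ be small and $\rho=Rh>K^2$. We work in the coordinates of $\theta$, where the frequencies lie within $O(1/\rho)$ of the graph of $\Phi$. A $K^{-1}$-square $\vartheta$ is \emph{significant} for $Q$ if $\|F_\vartheta\|_{L^6(Q)}\ge K^{-3}\|F_\theta\|_{L^6(Q)}$. The other squares contribute at most $K^{-1}\|F_\theta\|_{L^6(Q)}$, and can be absorbed. As in \cite{BG}, there are two possibilities. Either three significant squares have normals with determinant $\gtrsim K^{-2}$ in absolute value, or all significant normals lie within $O(1/K)$ of a plane $v^\perp$. We call $Q$ broad or narrow accordingly.

$\bullet$ \emph{Broad tiles.} For $z\in Q$ we have $\|F_\vartheta\|_{L^6(Q)}\lesssim_K\int|F_\vartheta(z+z')|(1+|z'|)^{-100}dz'$. We apply \eqref{eq:tri} to translates of the three functions and sum over the $O_K(1)$ triples. For each cube $B$ of side $\rho$ this yields
\[
\sum_{\text{broad }Q\subset B}\|F_\theta\|_{L^6(Q)}^3\lesssim_K\rho^{-3/2+\epsilon}\Big(\sum_\vartheta\|F_\vartheta\|_{L^2(w_B)}^2\Big)^{3/2}.
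\]
Also $\sum_{Q\subset B}\nu(Q+y)^2\lesssim_K\nu[\theta^*]\,\nu[\rho\theta^*]\le\Lambda/h$. Apply H\"older's inequality and sum over $B$. Returning to the original coordinates produces a factor $h^{4/3}$. So the broad tiles contribute to $N_\theta$ at most a constant $C_K$ times
\[
h^{4/3}(\Lambda/h)^{1/3}\rho^{-1+\epsilon}=\rho^\epsilon R^{-1}\Lambda^{1/3}.
\]

$\bullet$ \emph{Narrow tiles.} Write $v=(\bar v,v_3)=A_1X'+A_2Y'+A_3e_3$. On the significant squares, $|A_3|=|v_3-\partial_{\bar v}\Phi|\lesssim1/K$. By Lemma~\ref{lem:geom}(ii), those containing a point where $\min(|A_1|,|A_2|)\le\delta$ lie in a union $\mathcal S$ of $O(1)$ members of $\cF_\delta$. On the significant squares outside $\mathcal S$ we have $|\partial_{\bar v}^2\Phi|=2c_1|A_1A_2|\gtrsim\delta^2$.

Take linear coordinates $(y_1,y_2)$ with $\partial_{y_1}=\partial_{\bar v}$, and split the remaining squares into $O_\delta(1)$ groups of small diameter. Near each group, $\Phi-v_3y_1$ has a non-degenerate critical point in $y_1$. Its critical value $\psi(y_2)$ satisfies $|\psi''|=|\det D^2\Phi/\partial_{y_1}^2\Phi|\simeq_\delta1$. The squares lie within $O_\delta(1/K)$ of the critical curve, so on them $\Phi-v_3y_1=\psi(y_2)+O_\delta(K^{-2})$. Thus \eqref{eq:dec} applies to the cylinder in the direction $v$, and
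\[
\|F_\theta\|_{L^6(Q)}^2\lesssim\sum_{\theta'\in\cF_\delta}\|F_{\theta'}\|_{L^6(Q)}^2+C_\delta K^\epsilon\sum_\vartheta\|F_\vartheta\|_{L^6(w_Q)}^2.
\]

Combining both cases with \eqref{eq:transfer} and orthogonality,
\[
N_\theta\le C\max_{\theta'\in\cF_\delta}N_{\theta'}+C_\delta K^\epsilon\max_\vartheta N_\vartheta+C_K\rho^\epsilon R^{-1}\Lambda^{1/3}.
\]
Choose $\delta$ with $C\delta^\epsilon\le1/3$, then $K$ with $C_\delta K^{-\epsilon}\le1/3$, and then $C_*\ge3C_K$. This proves \eqref{eq:claim} for small caps.

A large cap with $a\le K\sigma$ splits into $O_K(1)$ small ones, so \eqref{eq:claim} holds for it with a larger $C_*$. If $a>K\sigma$, then Lemma~\ref{lem:geom}(i), \eqref{eq:dec} and \eqref{eq:transfer} give $N_\theta\lesssim K^\epsilon\max_\vartheta N_\vartheta$, and the induction closes again.
\end{proof}

\subsection{Heavy plates}
Inserting \eqref{eq:mass} in Proposition~\ref{prop:DZ} gives $\Lambda\simeq R^2\sup\eta^2/h$, which is too large for long thin caps. The following lemma recovers the loss. A \emph{plate} of size $(\ell_1,\ell_2)$ with unit normal $v$ is a set $\{y\in B(z,\ell_2):|(y-z)\cdot v|\le\ell_1\}$.

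\begin{lem}\label{lem:plates}
Let $\nu$ be a measure on $\R^3$ with $\nu[B(0,r)]\lesssim r^2$ for all $r>0$, and let $\ell_1\le\ell_2$. There is a Borel field of directions $v(z)$ such that every plate $S$ of size $(\ell_1,\ell_2)$, with normal $v$, satisfies
\[
\nu\{z\in S:\ \angle(v(z),\pm v)\ge\delta\}\lesssim\delta^{-1}\ell_1^{1/2}\ell_2^{3/2}.
\]
\end{lem}

\begin{proof}
Tile $\R^3$ by cubes of side $\ell_2$. In each cube, select plates $S_1,S_2,\dots$ for as long as possible, so that each covers new mass at least $\ell_1^{1/2}\ell_2^{3/2}$ in the cube. There are $O((\ell_2/\ell_1)^{1/2})$ of them. Let $v(z)$ be the normal of the first selected plate that contains $z$, and let it be a fixed direction if there is none.

A plate $S$ meets $O(1)$ cubes, and in each of them its uncovered part has mass less than $\ell_1^{1/2}\ell_2^{3/2}$. If $S$ and $S_j$ make an angle at least $\delta$, then $S\cap S_j$ is covered by $O(\delta^{-1}\ell_2/\ell_1)$ balls of radius $\ell_1$. It therefore has mass $O(\delta^{-1}\ell_1\ell_2)$. Summing over $j$ gives the claim.
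\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
Let $\mathcal M_\theta$ be the best constant in $\int|F_\theta|^2d\mu\le\mathcal M_\theta\|F_\theta\|_2^2$. We prove by induction that
\[
\mathcal M_\theta\le C_*(Rh)^\epsilon R^{-1/3+3\epsilon},
\]
first for small caps and then for large ones. We use a new constant $\delta$ depending on $\epsilon$. If $Rh\le\delta^{-2}$, then Bernstein's inequality and \eqref{eq:mass} give $\mathcal M_\theta\lesssim\eta\lesssim_\delta R^{-1/3}$. Large caps with $\delta a<\sigma$ split into $O_\delta(1)$ small ones.

Let $\theta_0$ be any other cap. In its coordinates, the measure $h_0^2\eta_0^{-1}\mu$ satisfies the hypothesis of Lemma~\ref{lem:plates}, by \eqref{eq:mass}. Apply the lemma to all pairs $1\le\ell_1\le\ell_2\le R^2$ of integer powers of $R^\epsilon$. This attaches $O(\epsilon^{-2})$ directions to each point $z$. A $\delta$-square $\vartheta$ is \emph{good for $z$} if, everywhere on $\vartheta\cap\cR$, both $X'$ and $Y'$ make an angle at least $\delta$ with all these directions and their opposites.

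By Lemma~\ref{lem:geom}(ii), the squares that are not good lie in $O(\epsilon^{-2})$ members of $\cF_\delta$. Hence
\begin{equation}\label{eq:pointwise}
|F_{\theta_0}(z)|^2\le C_\epsilon\sum_{\theta'\in\cF_\delta}|F_{\theta'}(z)|^2+2\delta^{-2}\sum_{\vartheta\text{ good for }z}|F_\vartheta(z)|^2.
\end{equation}

Let $\mu_\vartheta$ be the restriction of $\mu$ to the points for which $\vartheta$ is good. Take a cap $\theta\subset\vartheta$, and put $\bar a=a/a_0$ and $\bar b=b/b_0$. Suppose that $\bar a\ge\bar b$; the other case is symmetric. Let $\lambda\in\{1,Rh\}$. By \eqref{eq:nest}, in the coordinates of $\theta_0$ any translate of $\lambda\theta^*$ is covered by $O(1/\bar a)$ plates of size $(\lambda/\bar a,\lambda/\bar b)$. Their normal is the direction of $X'$ at the base point of $\theta$. Rounding the sizes up to powers of $R^\epsilon$, Lemma~\ref{lem:plates} gives
\[
\mu_\vartheta[\lambda\theta^*]\lesssim_\delta R^{2\epsilon}\,\frac{\eta_0}{h_0^2}\,\frac{\lambda^2}{(\bar a\bar b)^{3/2}}=R^{2\epsilon}\lambda^2\,\eta_0\,h_0^{-1/2}h^{-3/2}.
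\]
So Proposition~\ref{prop:DZ} applies to $\vartheta$ and $\mu_\vartheta$ with $\Lambda\simeq_\delta R^{2+4\epsilon}\eta_0^2/h_0$. Since $\eta_0^3\lesssim h_0$, we obtain $\int|F_\vartheta|^2d\mu_\vartheta\lesssim_\delta R^{-1/3+3\epsilon}\|F_\vartheta\|_2^2$. Integrating \eqref{eq:pointwise},
\[
\mathcal M_{\theta_0}\le3C_\epsilon\max_{\theta'\in\cF_\delta}\mathcal M_{\theta'}+C_\delta R^{-1/3+3\epsilon}.
\]
The induction closes if $3C_\epsilon\delta^\epsilon\le1/2$.
\end{proof}

\subsection{The two remaining cases}\label{sec:other}
For $\operatorname{Im}(\xi_1+i\xi_2)^3$, put $u+iw=(\xi_1+i\xi_2)^{3/2}$. Then $P_k=2uw$, $u\simeq1$, and
\[
\Gamma_{uu}=-\Gamma_{ww}=\omega(uX-wY),\qquad\Gamma_{uw}=\omega(uY+wX)+\tfrac83e_3,\qquad\omega=-\frac1{3(u^2+w^2)}.
\]
Up to signs, this has the form \eqref{eq:structure} with $\sigma=1$. The proof above applies, with small caps only.

For $\xi_1^k+\xi_2^k$ use the same $U,V,u,w$ as before, do not localize $w$, and set $\beta=1$. In \eqref{eq:structure} the term $c_1e_3$ moves from $\Gamma_{uw}$ to $\Gamma_{uu}$ and $\Gamma_{ww}$. Lemma~\ref{lem:geom}(i) still holds, and now $D^2\Phi$ is uniformly definite. Hence $|\partial_{\bar v}^2\Phi|\simeq1$ in the narrow case, no strips arise, and Proposition~\ref{prop:DZ} holds with square caps only. For squares $\eta^2\lesssim h$, so \eqref{eq:mass} allows $\Lambda\simeq R^2$. This completes the proof of Theorem~\ref{thm:plane}.

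\section{Building the counterexamples}\label{sec:build}

\subsection{Summing the scales}
At frequency $R$ we write $t=R^{1-k}\tau$. As in \cite{EPV}, different scales do not interfere because they reach a given point at different times.

\begin{lem}\label{lem:sum}
Fix $c\ne0$, $a_1\in\R$, $0\le\lambda<1$, $s_0>0$, $\chi\in C_c^\infty(\R)$ and a compact interval $I\not\ni0$. For $R$ in an unbounded set, let
\[
\widehat f_R(\xi)=\chi(\eta_1)g_R(\xi'),\qquad\xi_1=Ra_1+R^{1-\lambda}\eta_1,
\]
be supported in $\{|\xi|\lesssim R\}$, with $\|f_R\|_2\lesssim R^{-s_0}$. Assume that:
\begin{enumerate}
\item[(i)] on this support, each $\eta_1$-derivative of positive order of $R^{1-k}P(\xi)-c\xi_1$ is bounded uniformly in $R$;
\item[(ii)] there are sets $H_R\subset\R^{n-1}$ such that for every $x\in I\times H_R$ we have $|T_tf_R(x)|\gtrsim1$ at some time with $\tau=-x_1/c+o(1)$, uniformly in $x$.
\end{enumerate}
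If $R_j$ is sufficiently lacunary, then $f=\sum_jjf_{R_j}$ belongs to $H^s$ for all $s<s_0$, and
\[
\limsup_{t\to0}|T_tf(x)|=\infty\qquad\text{for all }x\in I\times\limsup_jH_{R_j}.
\]
\end{lem}

\begin{proof}
The regularity follows from the triangle inequality. Let $x_1\in I$. Unless $\tau$ lies between $-x_1/(2c)$ and $-2x_1/c$, we have $|x_1+c\tau|\gtrsim1+|\tau|$. The first $\eta_1$-derivative of the phase is $R^{1-\lambda}(x_1+c\tau)+O(|\tau|)$, and the higher ones are $O(|\tau|)$. Repeated integration by parts then gives $|T_tf_R(x)|\lesssim R^{-1}$.

By lacunarity, at each $(x,t)$ this bound holds for all $j$ but at most one. So for each $t$ the series $\sum_jjT_tf_{R_j}$ converges uniformly on $\{x_1\in I\}$ to a continuous function, and there is no ambiguity about its values. At the time given by (ii) for the scale $R_j$, its modulus is at least a constant times $j$ when $j$ is large.
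\end{proof}

\subsection{Flat boxes}
For $\alpha=n$, the next proposition is the criterion of \cite{RVV,Chu}.

\begin{prop}\label{prop:box}
Let $a\in\R^n$, let $v_1,\dots,v_n$ be a basis, and let $\lambda_i\in[0,1]$ with $\lambda_1<1$. Suppose that for some $c\neq0$ and all $R\ge1$,
\[
P_k\Big(a+\sum y_iv_i\Big)=P_k(a)+cy_1+O(1/R)\qquad\text{whenever }|y_i|\le R^{-\lambda_i}.
\]
If $d_2,\dots,d_n\in[0,1]$ add up to $n-\alpha$, then
\[
2s_c(\alpha)\ge1-\lambda_1+\sum_{i\ge2}d_i(1-\lambda_i).
\]
\end{prop}

\begin{proof}
We may assume that $v_i=e_i$. Put $\rho_i=R^{1-\lambda_i}$ and $\xi_i=Ra_i+\rho_i\eta_i$. Then
\[
R^{1-k}P(\xi)=RP_k(a)+c\rho_1\eta_1+\mathcal E_R(\eta).
\]
The polynomial $\mathcal E_R$ is uniformly bounded on the unit cube, so its coefficients are uniformly bounded.

Let $\varphi\ge0$ be a tensor product Schwartz function, with $\varphi\ge1$ on $[-1,1]^n$ and $\widehat\varphi$ supported in $[-1,1]^n$. Choose Ahlfors regular compact sets $E_i\subset[0,1]$ of dimension $1-d_i$. Let $\mathcal L$ be the set of $l=(l_2,\dots,l_n)\in\Z^{n-1}$ with $\operatorname{dist}(l_i,\rho_iE_i)\le1$ for all $i$, so that $\#\mathcal L\lesssim\prod_{i\ge2}\rho_i^{1-d_i}$. Define
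\[
f_R(x)=e(Ra\cdot x)\sum_{l\in\mathcal L}\varphi(\rho_1x_1,\ \rho_2x_2-l_2,\ \dots,\ \rho_nx_n-l_n).
\]
Then $\|f_R\|_2^2\lesssim\rho_1^{-1}\prod_{i\ge2}\rho_i^{-d_i}$.

Up to a unimodular factor, $T_tf_R(x)$ is the same sum with $x_1+c\tau$ in place of $x_1$ and $\varphi_\tau$ in place of $\varphi$, where $\widehat\varphi_\tau=\widehat\varphi\,e(\tau\mathcal E_R)$. For $|\tau|\le1$ we have $|\varphi_\tau(y)-\varphi(y)|\lesssim|\tau|(1+|y|)^{-2n}$. Take $I$ close to $0$ and $\tau=-x_1/c$. Then $|T_tf_R|\ge1/2$ on $I\times E_2\times\dots\times E_n$. This set does not depend on $R$ and has positive $\mathcal H^\alpha$ measure, so Lemma~\ref{lem:sum} concludes the proof.
\end{proof}

\begin{rmk}\label{rmk:iii}
For $P_k=\xi_1^k+W_k(\xi')$ we may take $a=e_1$, $\lambda_1=1/2$ and $\lambda_i=1/k$ for $i\ge2$. This gives $s_c(\alpha)\ge\frac14+\frac{k-1}{2k}(n-\alpha)$ for $\alpha\ge1$, which is larger than $(iii)$ of \eqref{eq:EPV} in its whole range.
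\end{rmk}

\subsection{Diagonal symbols}
\begin{proof}[Proof of Theorem~\ref{thm:diag}]
Let $1\le J\le n$ and $0<r_1<\dots<r_J$. Put
\[
c_i=\pm r_i^{-2}\prod_{j\ne i}(r_i-r_j)^{-1},\qquad\mathfrak m_j=\sum_ic_ir_i^j.
\]
The $c_i$ alternate in sign, and we fix the common sign so that $(-1)^ic_i>0$. By Lagrange interpolation, $\mathfrak m_2=\dots=\mathfrak m_J=0$ and $|\mathfrak m_1|=1/(r_1\cdots r_J)\ne0$. For $i\le J$ set
\[
\xi_i=|c_i|^{1/k}(1+r_iy_1+r_i^2y_2+\dots+r_i^Jy_J),
\]
which is an invertible affine change of variables. Give $y_j$ the weight $j$. In $\sum_{i\le J}(-1)^i\xi_i^k$, the coefficient of a monomial of weight $j$ is a multiple of $\mathfrak m_j$. Hence this sum equals $\mathfrak m_0+k\mathfrak m_1y_1$ plus terms of weight at least $J+1$.

In Proposition~\ref{prop:box} we can therefore take $\lambda_j=j/(J+1)$ for $j\le J$. If $J=k$, the sum is exactly affine on the $y_1$-axis, so we can instead take $\lambda_1=0$ and $\lambda_2=\dots=\lambda_k=1$. In the remaining variables we take the base point $0$. Each pair of consecutive variables gives one direction with $\lambda=0$, its diagonal, and one with $\lambda=1$. An unpaired variable gets $\lambda=1$.

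For the first statement, take $J=2\lceil\alpha\rceil-n$ and $m=n-\lceil\alpha\rceil$ pairs. Put $d_i=1$ on the $m$ diagonals. Assign the remainder $\lceil\alpha\rceil-\alpha$ to $y_2$, or to any other direction if $J=1$. This gives
\[
2s_c(\alpha)\ge\frac J{J+1}+m+(\lceil\alpha\rceil-\alpha)\frac{J-1}{J+1}=n-\alpha+\frac{2\alpha-n}{J+1}.
\]
If $2\lfloor\alpha\rfloor\ge n+k$, there is room for $J=k$ and $n-\lfloor\alpha\rfloor$ pairs. Distributing $n-\alpha$ among their diagonals gives $2s_c(\alpha)\ge1+n-\alpha$, which matches \eqref{eq:nondisp}.
\end{proof}

\section{Lines on the graph of an odd form}\label{sec:lines}

\subsection{Complex lines of high contact}
A \emph{pointed line} is a pair $(a,\ell)$, where $\ell$ is a projective line and $a\in\ell$.

\begin{thm}\label{thm:contact}
Let $N\ge2$, and let $G$ be a non-singular form on $\C^N$ of degree $k\ge\max(2,N-1)$. The pointed lines $(a,\ell)$ in $\mathbb P^{N-1}$ such that $G|_\ell$ vanishes at $a$ to order at least $N$ form a variety of dimension at most $N-3$.
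\end{thm}

For lines contained in $\{G=0\}$, this is the de Jong--Debarre conjecture and its extension to higher degrees, recently proved by Yu \cite{Yu}. We claim no novelty in that case, which suffices for Theorem~\ref{thm:odd}(a). For part (b) we also need lines that are only tangent, which were studied by Beheshti and Mukhopadhyay \cite{BM}. The proof below covers both cases. Its first step is a variant of the classical argument for the Monge--Cayley--Salmon theorem; compare \cite{La}.

\begin{proof}
Suppose that $\mathcal Y$ is a closed irreducible family of such pointed lines with $\dim\mathcal Y\ge N-2$. We regard lines as $2$-planes in $\C^N$, and identify subspaces with their Pl\"ucker vectors. Let $S\subset\C^N$ be the cone swept out by the lines, and put $m=\dim S$ and $r=N-m$.

$\bullet$ \emph{Step 1: the tangent planes of $S$ along a line.}
Near a general point of $\mathcal Y$, let $a(z),v(z)$ be a holomorphic basis of the line, with $a(z)$ the marked point. By generic smoothness, after renumbering the local coordinates $z_i$,
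\[
\Omega(y)=a\wedge v\wedge\bigwedge_{i=1}^{m-2}\partial_{z_i}(a+yv)
\]
represents the tangent space $T_{a+yv}S$ for general $y\in\C$. It is a non-zero polynomial in $y$ of degree at most $m-2$.

Removing common factors, the Gauss map of $S$ along $\ell$ is given by a homogeneous polynomial map $\Pi_\ell:\ell\to\bigwedge^m\C^N$. It has degree $e\le m-2$, has no zeros in $\ell\setminus\{0\}$, and is unique up to a scalar. On a dense Zariski open set $\mathcal Y^\circ$, the degree $e$ is constant and $\Pi_\ell$, up to this scalar, depends regularly on the point.

We claim that, after shrinking $\mathcal Y^\circ$,
\begin{equation}\label{eq:conormal}
\nabla G(a)\text{ annihilates the $m$-plane }\Pi_\ell(a),\qquad(a,\ell)\in\mathcal Y^\circ.
\end{equation}
Differentiate $G(a+yv)=O(y^N)$ in $y$ and in $z_i$, and use Euler's identity. This shows that $\nabla G(a+yv)$ pairs to $O(y^{N-1})$ with each factor of $\Omega(y)$. So the contraction of $\Omega(y)$ with $\nabla G(a+yv)$ is $O(y^{N-1})$. The lowest term of $\Omega(y)$ is a non-zero multiple of $y^i\Pi_\ell(a)$, with $i\le m-2<N-1$. This proves \eqref{eq:conormal}.

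Since $\nabla G(a)\ne0$, it follows that $r\ge1$. In particular $e\le N-3<k-1$.

$\bullet$ \emph{Step 2: a curve of lines through one point.}
Fix $(a_0,\ell_0)\in\mathcal Y^\circ$ and a smooth point $x\in\ell_0$ of $S$ that is not proportional to $a_0$. By the theorem on the dimension of fibers, the members of $\mathcal Y$ whose line contains $x$ form a set of dimension at least $\dim\mathcal Y+1-(m-1)\ge r$ at $(a_0,\ell_0)$.

Choose a subspace $H$ of dimension $r-1$ with $H\oplus\Pi_{\ell_0}(a_0)=\ker\nabla G(a_0)$. Imposing the $r-1$ equations $\nabla G(a)|_H=0$, we find a closed irreducible curve $\gamma\subset\mathcal Y$ through $(a_0,\ell_0)$ on which they hold and $x\in\ell$. The marked point is not constant on $\gamma$, because together with $x$ it determines the line.

Fix a Pl\"ucker vector $\Pi_x$ of $T_xS$, and normalize $\Pi_\ell(x)=\Pi_x$ along $\gamma$. By \eqref{eq:conormal}, we have $H\oplus\Pi_\ell(a)=\ker\nabla G(a)$ at all but finitely many points of $\gamma$. Identifying $\bigwedge^{N-1}\C^N$ with the dual of $\C^N$, this reads
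\begin{equation}\label{eq:section}
\Pi_\ell(a)\wedge H=q(a)\,\nabla G(a).
\end{equation}
Here $q$ is a non-zero rational section, on $\gamma$, of the pullback of $\mathcal O(e-k+1)$ by the marked point. This line bundle has negative degree.

$\bullet$ \emph{Step 3: the section $q$ has no poles.}
Let $(a,\ell)\in\gamma\cap\mathcal Y^\circ$, with $|a|=1$ and $a$ not proportional to $x$. There is a constant $C$, depending only on $S$ and $x$, with the following property. For $|t|\ge C$, the point $a+tx$ is a smooth point of $S$ whose tangent space is close to $T_xS$. The polynomial
\[
\pi(t)=\langle\Pi_\ell(a+tx),\Pi_x\rangle/|\Pi_x|^2
\]
is monic of degree $e$, and for $|t|\ge C$ it satisfies $0<|\Pi_\ell(a+tx)|\lesssim|\pi(t)|$. So its roots lie in $|t|<C$, and $|\pi|\le(2C)^e$ on $|t|=C$. By the maximum principle, $|\Pi_\ell(a)|\lesssim1$ uniformly along $\gamma$.

As $G$ is non-singular, $|\nabla G(a)|\gtrsim1$. Hence $q$ is bounded, by \eqref{eq:section}. It is therefore a non-zero regular section of a line bundle of negative degree on the normalization of $\gamma$, which is impossible.
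\end{proof}

Write $P_k(a+yv)=\sum_jB_j(a,v)y^j$. Each $B_j$ is a form of degree $k$ in $(a,v)$.

\begin{cor}\label{cor:regular}
If $n\le k$, the cone $\{B_1=\dots=B_n=0\}\subset\C^{2n}$ has dimension at most $n$.
\end{cor}

\begin{proof}
If $a$ and $v$ are dependent, then $a=0$, or $v=0$, or $B_1=0$ forces $P_k(a)=0$. Each of these sets of dependent pairs has dimension at most $n$.

An independent pair with $P_k(a)=0$ defines a pointed line as in Theorem~\ref{thm:contact}, with $G=P_k$ and $N=n$. Each pointed line comes from a three-dimensional set of pairs, so these pairs have dimension at most $(n-3)+3$.

If $P_k(a)\ne0$, rescale so that $P_k(a)=1$. The line through $(1,a)$ and $(0,v)$, marked at $(1,a)$, is as in Theorem~\ref{thm:contact} with $G=P_k(\xi)-\xi_0^k$ and $N=n+1$. Counting the two scalings, these pairs have dimension at most $(n-2)+2$.
\end{proof}

\subsection{Real lines and planes}
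This is the only place where the parity of $k$ matters.

\begin{lem}\label{lem:borsuk}
Let $B:\R^M\to\R^D$ have as components forms of the same odd degree. Let $Z\subset\C^M$ be an algebraic cone of codimension at least $D$ that contains their common zeros. Then $B$ takes every non-zero value on $\R^M\setminus Z$.
\end{lem}

\begin{proof}
Real subspaces are Zariski dense in the Grassmannian, so some real subspace $E$ of dimension $D$ meets $Z$ only at $0$. The map $B/|B|$ from the unit sphere of $E$ to $S^{D-1}$ is continuous and odd. By Borsuk's theorem it is onto, and homogeneity does the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $J=\min(n,k)$. By Bertini's theorem, the restriction of $P_k$ to some real subspace of dimension $J$ is non-singular. Apply Corollary~\ref{cor:regular} and Lemma~\ref{lem:borsuk} to this restriction. We obtain real vectors $a,v$ with $(B_1,\dots,B_J)=(1,0,\dots,0)$, that is,
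\[
P_k(a+yv)=P_k(a)+y+O(y^{J+1}).
\]
If $J=k$, the error term vanishes. Use Proposition~\ref{prop:box} with $v_1=v$ and $\lambda_i=1$ for $i\ge2$. We can take $\lambda_1=0$ if $n\ge k$, and $\lambda_1=1/(n+1)$ if $n<k$. Together with \eqref{eq:nondisp}, this proves (a) and (b).

For (c) we bound a singular locus, as is customary in the study of systems of forms; compare \cite{Br}. Let $B_\gamma(a,v_1,\dots,v_m)$, $1\le|\gamma|\le k$, be the coefficient of $y^\gamma$ in $P_k(a+\sum y_iv_i)$. There are $D=\binom{m+k}k-1$ of these forms, and by hypothesis $n\ge2D-1$.

Let $G=\sum b_\gamma B_\gamma$ with $b\in\C^D\setminus\{0\}$. On the $n$-dimensional subspace $\{v_i=z_ia,\ 1\le i\le m\}$, the form $G$ equals $P_k(a)$ times a non-zero polynomial in $z$. For general $z$, the critical cone of $G$ thus meets this subspace only at $0$, so it has codimension at least $n$. Taking the union over $[b]\in\mathbb P^{D-1}$, the differentials $dB_\gamma$ are independent outside a cone of codimension at least $n-D+1\ge D$. Hence the common zeros of the $B_\gamma$ have codimension at least $D$.

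The tuples with $v_1,\dots,v_m$ dependent have codimension $n-m+1\ge D$. Lemma~\ref{lem:borsuk} therefore gives a real $a$ and independent real $v_1,\dots,v_m$ with $P_k(a+\sum y_iv_i)=P_k(a)+y_1$. Apply Proposition~\ref{prop:box} with $\lambda_1=\dots=\lambda_m=0$, the other $\lambda_i=1$, and $d_2+\dots+d_m=n-\alpha$. The resulting bound matches \eqref{eq:nondisp}.
\end{proof}

\section{Divergence for convex symbols}\label{sec:convex}

Both remaining examples have the shape of Bourgain's \cite{Bo}: an interval of length $R^{1/2}$ in $\xi_1$ times a discrete set in $\xi'$. Let $\mathcal Z_R\subset\R^{n-1}$ be a $1$-separated set of points of size $O(R)$. Suppose that for $\zeta\in\mathcal Z_R$ and $|\eta|\le1$,
\begin{equation}\label{eq:expansion}
R^{1-k}P(Ra_1+R^{1/2}\eta_1,\ \zeta+\eta')=cR^{1/2}\eta_1+\Psi(\zeta)+O(1),\qquad c\neq0,
\end{equation}
where each $\eta_1$-derivative of the error is also $O(1)$. Let $H_R\subset[0,1]^{n-1}$, and assume the following.

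\begin{itemize}
\item[$(*)$] For every $x_1$ and every $x'\in H_R$ there is $\tau=-x_1/c+O(R^{-1/2})$ such that the numbers $x'\cdot\zeta+\tau\Psi(\zeta)$, $\zeta\in\mathcal Z_R$, all lie in one arc of length $1/100$ modulo $1$.
\end{itemize}

Let $\widehat f_R$ be the sum over $\zeta$ of copies of a non-negative tensor product bump in $\eta$ with small support, normalized so that $\int\widehat f_R=1$. Take $I$ close to $0$. For $x\in I\times H_R$ and $\tau$ as in $(*)$, the phase $x\cdot\xi+tP(\xi)$ stays in an arc of length $1/10$ on the support of $\widehat f_R$. Hence $|T_tf_R(x)|\ge1/2$. So Lemma~\ref{lem:sum} applies, with $s_0$ given by
\begin{equation}\label{eq:s0}
\|f_R\|_2^{-2}\simeq R^{1/2}\,\#\mathcal Z_R\gtrsim R^{2s_0}.
\end{equation}

\subsection{One prime for each variable}
Instead of estimating exponential sums as in \cite{ACP,EPV}, we put the frequencies in a congruence class on which the phase is affine. Such classes were used for the periodic Schr\"odinger equation in \cite{CGZ}. Here we use a different prime in each variable, and remove the resulting coefficients by irrational dilations.

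\begin{proof}[Proof of Theorem~\ref{thm:even}]
Fix $\gamma\ge1$. For large $Q$ put
\[
M=Q^\gamma,\qquad R=(Q^{n+k-3}M^k)^2,\qquad\kappa=Q^{2/k-1}/M.
\]
Choose distinct primes $p_2,\dots,p_n\in[Q,2Q]$. Let $\mathcal Z_R$ consist of the points with coordinates
\[
\zeta_i=R\kappa\,p_i^{-2/k}(1+p_im_i),\qquad m_i\in\Z\cap[0,M).
\]
They have size $O(R)$ and spacing $D_i=R\kappa p_i^{1-2/k}\simeq R/M$. The expansion \eqref{eq:expansion} holds with $a_1=1$, $c=k$ and $\Psi(\zeta)=R+R^{1-k}\sum\zeta_i^k$.

At the times $\tau=l/(R\kappa^k)$, $l\in\Z$, the binomial theorem gives
\[
\tau R^{1-k}\zeta_i^k=\frac{l(1+p_im_i)^k}{p_i^2}\equiv\frac l{p_i^2}+\frac{klm_i}{p_i}\pmod1.
\]
Let $H_R$ be the set of $x'\in[0,1]^{n-1}$ such that $|x_i-b_i/(p_iD_i)|\le c_0/R$ for some integers $b_i$, with $c_0$ small. For such $x'$, the phase $x'\cdot\zeta+\tau\Psi(\zeta)$ is a constant plus $\sum m_i(b_i+kl)/p_i+O(c_0)$ modulo $1$.

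By the Chinese remainder theorem, the congruences $kl\equiv-b_i\pmod{p_i}$ hold on an arithmetic progression of $l$. The corresponding values of $\tau$ have spacing $p_2\cdots p_n/(R\kappa^k)\simeq R^{-1/2}$. This proves $(*)$.

Put $d=(n-1)\log_R(M/Q)$. As $\gamma$ varies, $d$ takes every value in $[0,\frac{n-1}{2k})$. The definition of $R$ reads $(n+2k-3)\log_RQ+kd/(n-1)=1/2$. So \eqref{eq:s0} holds with
\[
2s_0=\frac12+(n-1)\log_RM=\frac12+d+\frac{n-1-2kd}{2(n+2k-3)}.
\]

It remains to measure $H=\limsup_jH_{R_j}$. The set $H_R$ consists of cubes of side $\simeq1/R$ centered on a lattice with spacings $\simeq R^{-1+d/(n-1)}$. If $d=0$, then $|H_R|\gtrsim1$, and so $|H|>0$.

For $d>0$ we use the Mass Transference Principle \cite{BV}: if $r_i\to0$ and $\limsup B(x_i,r_i^\beta)$ has full measure in a cube of $\R^{n-1}$, where $0<\beta<1$, then $\limsup B(x_i,r_i)$ has dimension at least $\beta(n-1)$. For $\beta<1-d/(n-1)$, the dilated balls cover the cube at every large scale. Hence $I\times H$ has dimension at least $n-d$. The theorem follows, because the bound is continuous in $d$ and $s_c$ is non-increasing.
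\end{proof}

\subsection{A bound independent of the symbol}
On a ball of relative radius $R^{-1/3}$ every symbol is essentially quadratic. Inside such a ball we use lattice points on a sphere and an equidistributed line, following Luc\`a and Rogers \cite{LuR}.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The map $\nabla P_k:\C^n\to\C^n$ is finite, so $D^2P_k(a)$ is non-degenerate at some real $a\neq0$. If it is indefinite, its null vectors span $\R^n$, and one of them is not orthogonal to $\nabla P_k(a)$. Proposition~\ref{prop:box} with $\lambda_1=1/3$ and the other $\lambda_i=1$ then gives $s_c(n)\ge1/3$, which is enough.

Otherwise the Hessian is definite, as it also is for $P=P_k=|\xi|^k$. The rest of the argument, including Lemma~\ref{lem:sum}, applies to that symbol as well. After a linear change of variables, $D^2P_k(a)=\pm2I$ and $\nabla P_k(a)=(c,g)$, with $c\ne0$ and $g\in\R^{n-1}\setminus\{0\}$.

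For a large integer $M$, put $R=M^{6(n-1)}$ and $\omega=(1,M^{-1},\dots,M^{2-n})$. Choose an orthogonal matrix $A$ with $A^Tg$ parallel to $\omega$. By pigeonholing, for a small constant $c_0$ there is $\nu\le c_0^2M^2$ such that $|m|^2=\nu$ has $\gtrsim M^{n-3}$ solutions $m\in\Z^{n-1}$. Let $\mathcal Z_R$ consist of the corresponding points $\zeta=Ra'+R^{2/3}M^{-1}Am$.

Taylor's formula at $a$ gives \eqref{eq:expansion}. The quadratic term is constant on $\mathcal Z_R$, so up to a constant
\[
x'\cdot\zeta+\tau\Psi(\zeta)=m\cdot R^{2/3}M^{-1}A^T(x'+\tau g).
\]
The segment $\{y\omega:0\le y\le M^{n-2}\}$ is $O(1/M)$-dense in $\R^{n-1}/\Z^{n-1}$, as one sees by choosing the digits of $y$ in base $M$. As $\tau$ runs over any interval of length $CR^{-1/2}$, the vector $R^{2/3}M^{-1}A^T(x'+\tau g)$ covers a translate of this segment, because $R^{1/6}/M=M^{n-2}$. It therefore comes within $O(1/M)$ of $\Z^{n-1}$.

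Since $|m|\le c_0M$, condition $(*)$ holds with $H_R=[0,1]^{n-1}$. Finally, \eqref{eq:s0} holds with $2s_0=\frac12+\frac{n-3}{6(n-1)}$.
\end{proof}

\end{document}
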